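\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{convention}{Convention}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cor}{\mathbf k}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\bi}{\mathbf i}
\newcommand{\se}{\mathsf e}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\ep}{\epsilon}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
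\newcommand{\la}{\lambda}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Lie}{\operatorname{Lie}}

\title[Classical groups and quiver Hecke algebras]
{Modular characters of symplectic and orthogonal groups from quiver Hecke algebras of finite type $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be one of the groups $SO_{2n}$, $SO_{2n+1}$, $Sp_{2n}$ over a field of characteristic $p$, with $p\neq2$ for $SO_{2n+1}$. Let $R$ be the quiver Hecke algebra of \emph{finite} type $D_{3n}$, $D_{3n+1}$, $D_{3n+2}$, respectively. We single out a family of simple $R$-modules indexed by the dominant weights of $G$. We prove that the weight multiplicities of the simple $G$-modules are the dimensions of explicit idempotent truncations of these $R$-modules. No lower bound on $p$ and no upper bound on the highest weight is required. It follows that the whole decomposition matrix of the Weyl modules of $G$ occurs among the decomposition numbers of one quiver Hecke algebra of finite type. The group $G$ is recovered from the R-matrices by Tannakian reconstruction.
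\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be the \emph{quiver Hecke algebra} of a simply-laced finite Cartan matrix over a field of characteristic $p$. Its simple modules give a basis of the coordinate ring of a maximal unipotent group (\cite{KL09}). For $p=0$ this is the upper global basis (\cite{R12,VV11}), and for $p>0$ it is called the \emph{dual $p$-canonical basis}. The two bases are compared by the decomposition numbers of $R$.

Kleshchev and Ram conjectured that these numbers are trivial (\cite[Conjecture 7.3]{KR11}). Williamson disproved this by means of parity sheaves (\cite{Mak15,Wil14}). His first example is in type $A_5$ with $p=2$ (see also \cite{BKM14}), and many more follow from \cite{Wil17}. In the other direction, McNamara showed that the modules corresponding to cluster monomials stay simple modulo $p$ (\cite{Mc21}). The simplest modules outside that class are Leclerc's \emph{imaginary} modules (\cite{Lec03}). Their powers in types $A_5$ and $D_4$ were studied by Baumann (\cite{Bau11}), and further imaginary families were found by Lee and Park (\cite{LP26}).

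Let $G$ be a reductive group in characteristic $p$. The characters of its simple modules are determined, for every $p$, by the $p$-canonical basis of an \emph{affine} Weyl group (\cite{RW22,Sob20}). For the general linear groups they can also be read from quiver Hecke algebras of \emph{affine} type, by the imaginary Schur--Weyl duality of Kleshchev and Muth (\cite{KM17}). That duality passes through the symmetric groups and produces Schur algebras. One is led to ask whether quiver Hecke algebras also contain the modular characters of the other classical groups. We know of no earlier result of this kind, nor of a conjecture predicting its form.

\medskip

In this paper we answer this question, and we show that finite type suffices. For $n\ge2$, we consider three cases:
\begin{equation}\label{eq:table}
\begin{array}{|c||c|c|c|c|}\hline
\text{Case}&G&a&m&\text{Type of }R\\ \hline\hline
\mathrm B&SO_{2n+1}&2n&n+1&D_{3n+1}\\
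\mathrm C&Sp_{2n}&2n+1&n+1&D_{3n+2}\\
\mathrm D&SO_{2n}&2n&n&D_{3n}\\ \hline
\end{array}
\end{equation}
Let $\varpi$ be the $a$-th fundamental weight. We denote by $\cS_k$ the category of graded $R(k\varpi)$-modules all of whose words begin and end with the letter $a$. Assume that $p\ne2$ in Case B. Our main results are the following.
\begin{enumerate}[{\rm(i)}]
\item The self-dual simple modules $D_p(d,\la)$ in $\cS_{2d}$ are indexed by the dominant weights $\la$ of $G$ with $\la_1\le d$. For explicit exact functors $\Phi_{2d,\mu}$, we have
$$\dim_q\Phi_{2d,\mu}\bigl(D_p(d,\la)\bigr)=\dim L(\la)_\mu,$$
where $L(\la)$ is the simple $G$-module of highest weight $\la$ (Theorem \ref{thm:main}).
\item The graded multiplicity of $D_p(d,\mu)$ in the reduction modulo $p$ of $D_0(d,\la)$ is the multiplicity of $L(\mu)$ in the Weyl module $V(\la)$. No other composition factor occurs (Corollary \ref{cor:dec}).
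\item Convolution products of these modules have the same composition multiplicities as tensor products of simple $G$-modules (Corollary \ref{cor:dec}).
\end{enumerate}
Thus, for a given $G$, a single finite Dynkin diagram serves for all weights and all admissible primes. For $p=2$ the simple characters of $SO_{2n+1}$ coincide with those of $Sp_{2n}$, so they are covered by Case C. We do not treat the exceptional groups.

\medskip

Let us describe the proof. The classes of the modules in $\cS_k$ are invariants of a bilinear form in $a$ variables. Evaluation on normal forms turns them into Weyl group invariant Laurent polynomials in $n$ variables. We show that the coefficients of these polynomials are the dimensions of the spaces $\Phi_{k,\mu}(X)$ (Proposition \ref{prop:chi}). We call $X$ \emph{pure} if all these spaces lie in degree zero, and we find pure modules having the spin characters, or the vector character of $Sp_{2n}$ (Proposition \ref{prop:gen}).

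On pure modules we construct a fiber functor under which the R-matrices become flips (Proposition \ref{prop:fiber}). This gives a group scheme $H$, which need not be reduced or reductive a priori. We identify the relevant quotient of $H$ with $G$ from its torus and the characters of its simple modules. This last step is modelled on the identification of the dual group in the geometric Satake equivalence (\cite{MV07}).

\smallskip

The paper has the following structure. Section \ref{sec:prel} collects the facts we need on quiver Hecke algebras. Section \ref{sec:inv} introduces the categories $\cS_k$ and their characters. Section \ref{sec:pure} constructs the pure generators, and Section \ref{sec:tann} constructs the group scheme. The main theorem is proved in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prel}

\begin{convention}\
\begin{enumerate}[{\rm(i)}]
\item The base field $\cor$ is algebraically closed, of characteristic $p\ge0$.
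\item Unless otherwise stated, modules over quiver Hecke algebras are graded and finite-dimensional, and morphisms have degree $0$. The grading shift is denoted by $q$.
\end{enumerate}
\end{convention}

\subsection{Quiver Hecke algebras}\label{ss:QHA}
Let $\xi_1,\dots,\xi_N,\xi_{-N},\dots,\xi_{-1}$ be a basis of a quadratic space with $(\xi_i,\xi_j)=\delta_{i,-j}$. Let $U$ be the upper unitriangular subgroup of $SO_{2N}$, with Lie algebra $\mathfrak n$ and Chevalley generators $e_i$. The simple roots are $\al_i=\ep_i-\ep_{i+1}$ for $i<N$ and $\al_N=\ep_{N-1}+\ep_N$. For $i<j$ the root subgroups act by
\begin{align*}
x_{\ep_i-\ep_j}(t)&\colon\ \xi_j\mapsto\xi_j+t\xi_i,\quad \xi_{-i}\mapsto\xi_{-i}-t\xi_{-j},\\
x_{\ep_i+\ep_j}(t)&\colon\ \xi_{-j}\mapsto\xi_{-j}+t\xi_i,\quad \xi_{-i}\mapsto\xi_{-i}-t\xi_{j}.
\end{align*}

Let $R=\bigoplus_\beta R(\beta)$ be the quiver Hecke algebra of type $D_N$ over $\cor$, with generators $e(\nu)$, $x_r$, $\tau_r$ as in \cite{KKK18}. We take $Q_{i,j}(u,v)=\pm(u-v)$ for adjacent $i,j$, and $Q_{i,j}=1$ for distinct non-adjacent $i,j$. We write $E_i$ and $E_i^*$ for the functors which remove a first and a last letter $i$. The corresponding crystal data are $\eps_i,\tilde e_i$ and $\eps_i^*,\tilde e_i^*$. For modules $X$ and $Y$ over $R(\beta)$ and $R(\beta')$ with $(\beta,\beta')$ even, we normalize the convolution product by
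$$X\odot Y:=q^{(\beta,\beta')/2}X\circ Y.$$

We use the following known facts and their mirror images for $E_i^*$.
\begin{enumerate}[{\rm(F1)}]
\item (\cite{KL09}) Define $[X]$ by $\langle[X],e_{\nu_1}\cdots e_{\nu_r}\rangle=\dim e(\nu)X$. This identifies the Grothendieck ring at $q=1$ with $\Z[U]$. The self-dual simple modules give a $\Z$-basis, and $E_i$ corresponds to the derivative along left translation by $x_{\al_i}$.
\item (\cite[Section 3.2]{KL09}) Let $X$ be self-dual and simple, and let $h=\eps_i(X)$. Then $E_i^{(h)}X$ is self-dual and simple, and together with $h$ it determines $X$. In particular, the kernel of any power of $E_i$ on $\Q[U]$ is spanned by simple classes.
\item (\cite{R12,VV11}, \cite[Section 5]{Kas93}) If $p=0$, the self-dual simple modules form the upper global basis. Hence, if $X$ is such a module and $\eps_i(X)=2$, the composition factors of $E_iX$ are $q\tilde e_iX$, $q^{-1}\tilde e_iX$ and self-dual modules killed by $E_i$.
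\item (\cite[Section 4]{KS17}) A simple module in characteristic $0$ has a reduction modulo $p$, which has the same graded character.
\end{enumerate}

\begin{lemma}\label{lem:selfext}
If $X$ is simple, then every exact sequence $0\to X\to E\to X\to0$ splits.
\end{lemma}
\begin{proof}
We use induction on the height of the weight $\beta$ of $X$. Choose $i$ with $h:=\eps_i(X)>0$. The restriction of $X$ to $R(h\al_i)\otimes R(\beta-h\al_i)$ is $L(i^h)\boxtimes X'$ with $X'$ simple. Moreover $L(i^h)\circ X'$ has simple head $X$, which occurs in it only once (\cite[Section 3.2]{KL09}).

The two composition factors of the restriction of $E$ have the same shift, so the center of $R(h\al_i)$ acts on it by zero in positive degrees. Hence this restriction is $L(i^h)\boxtimes E'$ for a self-extension $E'$ of $X'$, which splits by induction. By adjunction, $E$ is the sum of two quotients of $L(i^h)\circ X'$. Each of them has length at most one.
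\end{proof}

\begin{lemma}\label{lem:parity}
Let $X$ be simple, and let $u\in e(\nu)X$ and $u'\in e(\nu')X$ be non-zero and homogeneous. Then $\deg u'-\deg u\equiv\deg\tau_we(\nu)\bmod 2$ for any permutation $w$ with $w\nu=\nu'$.
\end{lemma}
\begin{proof}
Orient the Dynkin diagram, and let $\pi(\nu)$ be the number of pairs $r<r'$ with an arrow $\nu_r\to\nu_{r'}$. By inspection of the generators, $e(\nu')Re(\nu)$ lies in degrees congruent to $\pi(\nu)+\pi(\nu')$ modulo $2$.
\end{proof}

\subsection{Divided words}
Fix a word $\bi=(i_1,\dots,i_l)$. For $\ba\in\Z_{\ge0}^l$, let $e_\ba$ be the idempotent of the word $i_1^{a_1}\cdots i_l^{a_l}$, whose positions are divided into $l$ \emph{blocks}. We set
$$\Phi_\ba(X):=\{u\in e_\ba X\mid \tau_ru=0\text{ whenever $r$ and $r+1$ lie in one block}\}.$$
A nil-Hecke algebra is a matrix algebra over its center. Hence $\Phi_\ba$ is exact, and the polynomials which are symmetric in each block act on it. We shift its grading so that $\dim_qe_\ba X=\prod_s[a_s]!\,\dim_q\Phi_\ba(X)$. Then
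$$\dim\Phi_\ba(X)=\langle[X],e_{i_1}^{(a_1)}\cdots e_{i_l}^{(a_l)}\rangle,$$
and $\dim_q\Phi_\ba(X)$ is bar-invariant if $X$ is self-dual. The shuffle lemma (\cite[Lemma 2.20]{KL09}) gives
\begin{equation}\label{eq:shuffle}
\dim_q\Phi_\ba(X\odot Y)=\sum_{\ba'+\ba''=\ba}q^{\{\ba',\ba''\}/2}\dim_q\Phi_{\ba'}(X)\,\dim_q\Phi_{\ba''}(Y),
\end{equation}
where $\{\ba',\ba''\}:=\sum_{s<t}(\al_{i_s},\al_{i_t})(a'_sa''_t-a'_ta''_s)$.

\begin{lemma}\label{lem:word}
Assume that $\beta_r:=\al_{j_1}+\dots+\al_{j_r}$ is a root for $1\le r\le l$. Modulo the right ideal generated by $e_{j_2},\dots,e_{j_l}$, we have
$$e_{j_1}^{(h)}\cdots e_{j_r}^{(h)}\equiv(\pm e_{\beta_r})^{(h)},\qquad
e_{j_1}^{(h)}\cdots e_{j_{r-1}}^{(h)}e_{j_r}^{(h+1)}\equiv0\quad(r\ge2),$$
with signs independent of $h$.
\end{lemma}
\begin{proof}
For $A=e_{\beta_{r-1}}$ and $B=e_{j_r}$, the element $C=[A,B]=\pm e_{\beta_r}$ commutes with $A$ and $B$. Hence $A^{(h)}B^{(h')}=\sum_iB^{(h'-i)}C^{(i)}A^{(h-i)}$, and both assertions follow by induction on $r$.
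\end{proof}

\subsection{R-matrices}\label{ss:R}
We recall some results of \cite[Section 1]{KKK18}. The \emph{intertwiners} are given by $\varphi_re(\nu)=\tau_re(\nu)$ if $\nu_r\ne\nu_{r+1}$, and otherwise by
\begin{equation}\label{eq:phi}
\varphi_re(\nu)=\bigl(\tau_r(x_r-x_{r+1})+1\bigr)e(\nu)=\bigl((x_{r+1}-x_r)\tau_r-1\bigr)e(\nu).
\end{equation}
They satisfy the braid relations and $\varphi_wx_r=x_{w(r)}\varphi_w$. We have $\varphi_w\tau_r=\tau_{w(r)}\varphi_w$ if $w(r+1)=w(r)+1$. Finally, $\varphi_r^2e(\nu)$ equals $e(\nu)$ if $\nu_r=\nu_{r+1}$, and $Q_{\nu_r,\nu_{r+1}}(x_r,x_{r+1})e(\nu)$ otherwise.

Let $X_z=\cor[z]\otimes X$ be the affinization, on which $x_r$ acts as $x_r+z$. The R-matrix $X_{z_1}\circ Y_{z_2}\to Y_{z_2}\circ X_{z_1}$ sends $u\otimes v$ to $\varphi_w(v\otimes u)$, where $w$ exchanges the two groups of strands. Dividing it by the largest possible power of $z_1-z_2$, we obtain a homogeneous map which does not vanish at $z_1=z_2=0$.

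\section{Levi-invariant modules}\label{sec:inv}

\subsection{Invariants of a bilinear form}
Let $(a,m)$ be as in \eqref{eq:table}, and let $N=a+m$. For the purpose of induction we also allow the smaller values of $n$, down to $(a,m)=(2,1)$, $(2,2)$ and $(1,1)$.

Set $\varpi=\ep_1+\dots+\ep_a$ and $J=\{j\mid(\al_j,\varpi)=0\}$. For $m\ge2$, the set $J$ consists of all $j\neq a$. Let $U=U_P\rtimes U_J$ be the corresponding decomposition, and let $L'=SL_a\times SO_{2m}$.

\begin{definition}
For $k\ge0$ with $ka$ even, $\cS_k$ is the category of $R(k\varpi)$-modules killed by $E_j$ and $E_j^*$ for all $j\in J$. We denote by $K_k\subset\Q[U]$ the $\Q$-span of their classes.
\end{definition}

The category $\cS:=\bigoplus_k\cS_k$ is stable under subquotients, extensions and $\odot$. By (F2), $K_k$ is the space of functions of weight $k\varpi$ which are invariant under $U_J$ on both sides. In particular, it does not depend on $p$. Such a function is determined by its restriction to $U_P$. This restriction is a highest weight vector of weight zero for the conjugation action of $L'$, so it is $L'$-invariant.

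Decompose the quadratic space as $V_+\oplus V_0\oplus V_-$, where $V_\pm$ is spanned by $\xi_{\pm1},\dots,\xi_{\pm a}$. Write $w=w^++w^0+w^-$ accordingly. For $g\in U$, put $w_r=g\xi_{-r}$ and
$$z(g):=\bigl((w_r^+,w_{r'}^-)\bigr)_{1\le r,r'\le a},\qquad x(g):=(w_1^0,\dots,w_a^0).$$
Then $z+z^T$ is the negative of the Gram matrix of $x$. The matrices $x$ and $z-z^T$ are coordinates on $U_P$.

We say that a polynomial $F(z)$ has \emph{weight} $k$ if $F(h^Tzh)=\det(h)^kF(z)$. Since $2m\ge a$, the first fundamental theorem for $SO_{2m}$ gives
\begin{equation}\label{eq:K}
K_k=\begin{cases}\{F(z)\}&\text{in Cases B and C,}\\
\{F(z)+F'(z)\det x\}&\text{in Case D,}\end{cases}
\end{equation}
where $F$ has weight $k$ and $F'$ has weight $k-1$.

\subsection{Reduction of the rank}
Assume that $a\ge2$. We set $b=a+1$ and
$$\gamma=\ep_1+\ep_b,\qquad\eta=\ep_2-\ep_b,\qquad\zeta=\ep_3-\ep_b.$$
Let $U'$ and $U''$ be the subgroups of $U$ which involve only the $\xi_{\pm i}$ with $i\ge2$ and $i\ge4$, respectively. On them we define $z$ and $x$ with respect to $(a-1,m)$ and $(a-2,m-1)$. Thus $z(g'')$ uses the indices $4,\dots,b$.

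\begin{lemma}\label{lem:peel}
Let $g=x_\gamma(u)\,g'\,x_\gamma(v)$ with $g'\in U'$.
\begin{enumerate}[{\rm(i)}]
\item We have $z(g)=\begin{pmatrix}0&v\ell^T\\u\ell&z(g')\end{pmatrix}$, where $\ell_r=(g'\xi_{-r},\xi_b)$ for $2\le r\le a$.
\item Let $g'=x_\eta(s)\,g''\,x_\zeta(t)$ with $g''\in U''$. If $F$ has weight $k$, then
$$F(z(g))=(\pm st)^k\,F\Bigl(\bigl(\begin{smallmatrix}0&v\\u&0\end{smallmatrix}\bigr)\oplus z(g'')\Bigr).$$
In Case D, we also have $\det x(g)=\pm st(u+v)\det x(g'')$.
\end{enumerate}
For $a=2$, the terms involving $t$ and $g''$ are to be omitted.
\end{lemma}
\begin{proof}
(i) We have $g\xi_{-1}=\xi_{-1}-u\xi_b-v\,g'\xi_b$ and $g\xi_{-r}=g'\xi_{-r}+u\ell_r\xi_1$ for $r\ge2$. Since $(g'\xi_b)^+=g'\xi_b-\xi_b$ and $(g'\xi_b,g'\xi_{-r})=0$, the formula follows.

\smallskip\noindent
(ii) We may assume that $st\ne0$. For $4\le r\le b$, let $y_r=g''\xi_{-r}$. Let $\kappa_r$ and $\kappa_r'$ be the coefficients of $\xi_b$ and $\xi_{-b}$ in $y_r$. The span of $g'\xi_{-2},\dots,g'\xi_{-a}$ has the basis
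$$P=\xi_{-b}-s^{-1}\xi_{-2},\qquad
B_r=y_r+s\kappa_r\xi_2-\kappa'_rP-\delta_{r,b}\,t^{-1}\xi_{-3}\quad(4\le r\le b).$$
The $V_-$-components of these vectors have determinant $\pm(st)^{-1}$. The linear form $(\,\cdot\,,\xi_b)$ is $1$ on $P$ and $0$ on every $B_r$, and $P^+=0$.

In $(B_r^+,B_{r'}^-)$, the term $\kappa_r\kappa'_{r'}$ which $z(g'')_{rr'}$ receives from $\xi_{\pm b}$ is absent, and the same term comes from $\xi_{\pm2}$. Hence $(B_r^+,B_{r'}^-)=z(g'')_{rr'}$. By (i), $z(g)$ is congruent to
$$\begin{pmatrix}0&v&0\\u&0&0\\0&*&z(g'')\end{pmatrix}$$
through a matrix of determinant $\pm(st)^{-1}$. Multiply the first two basis vectors by $c^{-1}$ and $c$, and let $c$ tend to $0$. This removes the block $*$ without changing $F$, and proves the first formula. The second one follows from $(\det x)^2=\pm\det(z+z^T)$. For $a=2$ there are no vectors $B_r$, and the proof is the same.
\end{proof}

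\subsection{Characters}
The root $\gamma$ is conjugate under the Weyl group of $L'$ to a simple root outside $J$. We choose a word $\bi_\gamma=(j_1,\dots,j_l)$ for $\gamma$ as in Lemma \ref{lem:word}, with $j_2,\dots,j_l\in J$. If $m\ge2$, then $j_1=a$. We define recursively
\begin{equation}\label{eq:word}
\bi:=\bi_\gamma*(a,a-1,\dots,2)*\bi''*(3,4,\dots,a)*\bi_\gamma^{\mathrm{rev}},
\end{equation}
where $\bi''$ is the word attached to $U''$. For $\mu\in(\frac k2+\Z)^n$ with all $|\mu_i|\le\frac k2$, let $\ba(k,\mu)$ be the vector whose entries on the five segments of \eqref{eq:word} are
$$\tfrac k2+\mu_1,\qquad k,\qquad \ba''\bigl(k,(\mu_2,\dots,\mu_n)\bigr),\qquad k,\qquad\tfrac k2-\mu_1 .$$
For $a=2$ the third and fourth segments are empty. For $(a,m)=(1,1)$ the word consists of the two letters of $D_2$, each with entry $k/2$. Note that $\ba(k,\mu)$ is linear in $(k,\mu)$.

\begin{definition}
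For $X\in\cS_k$, we set $\Phi_{k,\mu}(X):=\Phi_{\ba(k,\mu)}(X)$ and
$$\Phi(X):=\bigoplus_\mu\Phi_{k,\mu}(X),\qquad\chi_q(X):=\sum_\mu\dim_q\Phi_{k,\mu}(X)\,y^\mu.$$
Its value $\chi(X)$ at $q=1$ defines a linear map $\chi$ on $K_k$, which is independent of $p$.
\end{definition}

Let $W$ be the Weyl group of $G$. It acts on $\Q^n$, whose standard basis we denote by $\se_1,\dots,\se_n$.

\begin{prop}\label{prop:chi}\
\begin{enumerate}[{\rm(i)}]
\item The map $\chi$ is multiplicative, and it is injective on each $K_k$.
\item $\chi(X)$ is $W$-invariant for every $X\in\cS$.
\item $\chi(K_{2d})$ is the space of all $W$-invariants supported in $\Z^n\cap[-d,d]^n$.
\item We have $\chi_q(X\odot Y)=\chi_q(X)\chi_q(Y)$. In \eqref{eq:shuffle} with $\ba=\ba(k,\mu)$, only vectors of the form $\ba(k',\mu')$ and $\ba(k'',\mu'')$ contribute, and the powers of $q$ are trivial.
\end{enumerate}
\end{prop}
\begin{proof}
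Let $f\in K_k$. The root vector $e_\gamma$ commutes with $e_j$ for $j\in J$. By Lemma \ref{lem:word} and its mirror image, when pairing with $f$ we may replace the four outer segments of \eqref{eq:word} by divided powers of $\pm e_\gamma$, $\pm e_\eta$, $\pm e_\zeta$ and $\pm e_\gamma$. So we are extracting a coefficient of
$$f\bigl(x_\gamma(u)x_\eta(s)g''x_\zeta(t)x_\gamma(v)\bigr).$$
By \eqref{eq:K} and Lemma \ref{lem:peel}, this function is homogeneous of degree $k$ in $s$, in $t$ and in $(u,v)$. Its coefficients lie in the space $K_k$ of $U''$, so we can iterate.

Define $\bar f(u,v)$ by substituting
$$z=\bigoplus_{i=1}^n\begin{pmatrix}0&v_i\\u_i&0\end{pmatrix}\quad(\text{followed by $\oplus\,(1)$ in Case C}),\qquad\det x=\pm\prod_i(u_i+v_i).$$
We conclude that the coefficient of $y^\mu$ in $\chi(f)$ is that of $\prod_iu_i^{k/2+\mu_i}v_i^{k/2-\mu_i}$ in $\bar f$, up to a sign which is multiplicative in $(k,\mu)$.

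\smallskip\noindent
(i) Multiplicativity is now clear. A complex bilinear form for which $z^{-T}z$ has distinct eigenvalues is congruent to one of the above forms, and such forms are dense. Hence $F\mapsto\bar F$ is injective. In Case D, the exchange $u_1\leftrightarrow v_1$ multiplies the two terms of \eqref{eq:K} by $(-1)^k$ and $(-1)^{k-1}$, so they cannot cancel.

\smallskip\noindent
(ii) Permuting the pairs $(u_i,v_i)$ and exchanging $u_i$ with $v_i$ are congruences of determinant $1$ and $-1$. Hence $W$ preserves $\bar f$ up to sign. Since $\chi(X)$ has non-negative coefficients, it is $W$-invariant.

\smallskip\noindent
(iii) The coefficients of $\det(z+\tau z^T)$ as a polynomial in $\tau$ lie in $K_2$. We have
$$\det\begin{pmatrix}0&v+\tau u\\u+\tau v&0\end{pmatrix}=-uv\bigl(1+\tau(u/v+v/u)+\tau^2\bigr).$$
So, after division by $\prod_iu_iv_i$, these coefficients span the elementary symmetric functions of the $u_i/v_i+v_i/u_i$. In Case D, the element $\Pf(z-z^T)\det x$ gives in addition $\prod_i(u_i/v_i-v_i/u_i)$. Products of $d$ such elements span a space of the required dimension.

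\smallskip\noindent
(iv) By (i), the terms of the stated form already account for the full dimension in \eqref{eq:shuffle}, so the other terms vanish. It remains to show that $\{\,,\}$ vanishes on the span of the vectors $\ba(k,\mu)$.

This span is generated by $\ba(2,0)$ and the vectors $\bb_i=\ba(0,\se_i)$, defined by linearity. The vector $\bb_1$ is $1$ on the first segment and $-1$ on the last one. The letters between these segments have total weight $k(\varpi-\gamma)$ in $\ba(k,\mu)$. Hence
$$\{\bb_1,\ba(k,\mu)\}=2\bigl(\gamma,k(\varpi-\gamma)\bigr)+k(\gamma,\gamma)=-2k+2k=0.$$
The same computation applies to $\bb_i$ in the $i$-th step of the recursion, because the letters outside that step contribute equally and with opposite signs to the two segments.
\end{proof}

By (i), the exact functor $\Phi$ is faithful on $\cS$. Moreover, the characters of the self-dual simple modules in $\cS_k$ are linearly independent.

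\section{Pure modules}\label{sec:pure}

\begin{definition}
A module $X\in\cS$ is \emph{pure} if $\Phi(X)$ is concentrated in degree $0$.
\end{definition}

Pure modules are stable under subquotients, extensions and $\odot$. A simple module is pure if and only if it is self-dual and $\Phi(X)$ lies in a single degree. For a weight $\mu$, we write $o(\mu)$ for the sum of the monomials in the orbit $W\mu$.

\begin{prop}\label{prop:gen}
There exist the following pure simple modules, whose classes in $\Z[U]$ do not depend on $p$:
\begin{enumerate}[{\rm(i)}]
\item in all cases, $\Delta\in\cS_2$ with $\chi(\Delta)=1$;
\item in Case B, $S\in\cS_1$ with $\chi(S)=o(\frac12,\dots,\frac12)$;
\item in Case D, $S^\pm\in\cS_1$ with $\chi(S^\pm)=o(\frac12,\dots,\frac12,\pm\frac12)$;
\item in Case C, $M\in\cS_2$ with $\chi(M)=o(\se_1)$.
\end{enumerate}
Moreover, $X\odot\Delta$ is simple for every simple $X\in\cS$.
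\end{prop}

We call these modules the \emph{generators}. It suffices to construct them for $p=0$ as self-dual simple modules. Indeed, they are then pure because their characters are multiplicity-free. Their reductions are simple because every composition factor has a non-zero $W$-invariant character.

We write $\partial_\gamma$ and $\partial_\gamma^*$ for the derivatives along left and right translation by $x_\gamma$. Let $f\in K_2$. Then $\partial_\gamma^3f=0$ for weight reasons. The weight $2\varpi-2\gamma$ does not involve $\ep_1$, so the second derivatives of $f$ are determined by their restrictions to $U'$. Lemma \ref{lem:peel}\,(i) shows that
$$\det\bigl(z(g)+\tau z(g)^T\bigr)=(u+\tau v)(v+\tau u)\,h(g',\tau)$$
for a polynomial $h$. Let $f_0$ and $f_1$ be the coefficients of $\tau^0$ and $\tau^1$ in $\det(z+\tau z^T)$. We obtain
\begin{equation}\label{eq:f01}
\partial_\gamma^2f_0=\partial_\gamma^{*2}f_0=0,\qquad
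\partial_\gamma^{(2)}f_1=\partial_\gamma^{*(2)}f_1=\partial_\gamma\partial_\gamma^*f_0\ne0.
\end{equation}
These are identities between functions on $U_P$ derived from $L'$-invariants. By conjugation, they also hold with $\al_a$ in place of $\gamma$.

\subsection{The module $\Delta$ and the spin modules}

\begin{proof}[Proof of Proposition \ref{prop:gen}\,{\rm(i)--(iii)} and of the last assertion]
(i) Let $X\in\cS_2$ be simple with $\eps_a(X)\le1$. Then $\chi(X)$ has no term with $\mu_1=1$, so it is constant by $W$-invariance. Hence there is at most one such self-dual module. By \eqref{eq:f01} and (F2), it exists, and $f_0$ is a multiple of its class. We call it $\Delta$. Since $f_0\in\Z[U]$ and $\chi(f_0)=\pm1$, we have $[\Delta]=\pm f_0$ and $\chi(\Delta)=1$.

For the last assertion, let $p$ be arbitrary. The module $\Delta\odot\Delta$ is simple, because its character is $1$. By \cite[Corollary 3.8]{KKOP18}, the invariant $\mathfrak d$ of \cite{KKKO18} satisfies
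$$\mathfrak d(L(i),\Delta)=\eps_i(\Delta)+\eps_i^*(\Delta)-(\al_i,2\varpi)=0\qquad\text{for all }i.$$
By subadditivity, $\mathfrak d(X,\Delta)=0$ for all simple $X$. Since $\Delta$ is real, $X\odot\Delta$ is simple (\cite[Section 3.2]{KKKO18}).

\smallskip\noindent
(ii) We have $\dim K_1\le1$ by Proposition \ref{prop:chi}. The element $\Pf(z-z^T)\in K_1$ is integral, and all the coefficients of its character are $\pm1$. So, up to sign, it is the class of a simple module.

\smallskip\noindent
(iii) Here $\dim K_1\le2$. Modulo $2$, the matrix $z-z^T$ is the Gram matrix of $x$ for an alternating form of Pfaffian $1$. Hence $\frac12(\Pf(z-z^T)\pm\det x)\in\Z[U]$. Up to signs and order, these are two functions $f^\pm$ whose characters are the two orbit sums in (iii). They form a basis of $K_1\cap\Z[U]$.

The two simple classes form another basis, and their coordinates in $f^\pm$ are non-negative. The diagram automorphism permutes the simple classes. It fixes $z$ and changes the sign of $\det x$, so it exchanges $f^+$ and $f^-$. Thus the simple classes are $cf^++c'f^-$ and $c'f^++cf^-$ with $c^2-c'^2=\pm1$. Therefore they are $f^\pm$.
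\end{proof}

\subsection{The vector module in the symplectic case}

\begin{proof}[Proof of Proposition \ref{prop:gen}\,{\rm(iv)}]
Let $p=0$. We use induction on $n\ge1$. Write $\bi_\gamma=(a,j_2,\dots,j_l)$ and set
$$\mathsf w=E_{j_l}\cdots E_{j_2},\qquad\sL=\mathsf wE_a.$$
Let $\mathsf w^*$ and $\sR=\mathsf w^*E_a^*$ be their mirror images. The functors $\sL$ and $\sR$ commute. On modules killed by $E_j$, respectively $E_j^*$, for all $j\in J$, they induce $\pm\partial_\gamma$ and $\pm\partial^*_\gamma$.

For $X\in\cS$, Lemma \ref{lem:word} shows that each letter of $\mathsf w$ is applied to a subquotient of $E_aX$ with the largest possible exponent. So, by (F2), $\mathsf w$ sends a self-dual simple subquotient of $E_aX$ to a self-dual simple module or to zero. The same holds for $\mathsf w^*$, also after applying $\sL$.

\smallskip\noindent
\textbf{(Step 1):} We construct $M$. The module $\sR\Delta$ is simple, and it is killed by $E_j$ and $E_j^*$ for $j\in J$. Its class is a highest weight vector of the $L'$-module $\Q[U_P]$. The simple classes in $\Q[U_P]$ form the upper global basis of this module. Hence the extremal vectors generated by $[\sR\Delta]$ are simple classes up to sign (\cite[Section 5]{Kas93}).

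Taking the lowest one, we obtain a self-dual simple module $Z$ with $\mathsf wZ\simeq\sR\Delta$, whose class restricts to $\pm\partial^*_{\al_a}f_0$ on $U_P$. By \eqref{eq:f01} for $\al_a$, we have $\eps_a(Z)=1$ and $E_a^{(2)}f_1=\pm[E_aZ]$. By (F2), the expansion of $f_1$ contains exactly one simple module $M$ with $\eps_a(M)=2$. Its coefficient is $\pm1$, and $\tilde e_aM\simeq Z$. The only other module which can occur is $\Delta$. Hence
$$\chi(M)=o(\se_1)+c\qquad\text{for some }c\in\Z_{\ge0}.$$
Together with the mirror argument, we have obtained
\begin{equation}\label{eq:tildee}
\mathsf w(\tilde e_aM)\simeq\sR\Delta,\qquad\mathsf w^*(\tilde e_a^*M)\simeq\sL\Delta,\qquad\sR\sR\Delta=\sL\sL\Delta=0.
\end{equation}

\smallskip\noindent
\textbf{(Step 2):} We show that all composition factors of $\sR\sL M$ are self-dual. Let $\mathsf x$ be the degree $2$ endomorphism of the functor $E_a^*$ given by the last variable $x_r$. Suppose that $X$ is self-dual and simple with $\eps_a^*(X)=2$. Then $\mathsf x$ is non-zero on $E_a^*X$, since it is non-zero on every non-zero module over the nil-Hecke algebra of rank two. Comparing shifts in (F3), we see that its image is $q\tilde e_a^*X$. Apply this to $M$. By \eqref{eq:tildee}, $\mathsf x$ acts by zero on $\sL\sR M=\sR\sL M$.

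By (F3) and \eqref{eq:tildee}, every composition factor $X$ of $\sL M$ with $\sR X\ne0$ is self-dual. We have $\eps_a^*(X)\le2$. If $\eps_a^*(X)=1$, then $\sR X$ is self-dual and simple. If $\eps_a^*(X)=2$, then $\mathsf w^*(\tilde e_a^*X)=0$, because $\mathsf x$ vanishes on $\sR X$. By (F3) again, the composition factors of $\sR X$ are self-dual.

\smallskip\noindent
\textbf{(Step 3):} We show that $M$ is pure. The class of $\sR\sL M$ is a function on $U'$ of weight $2(\ep_2+\dots+\ep_a-\ep_b)$. It is invariant under $U_J\cap U'$ on both sides, and hence under the group $SL_{a-1}$ on the indices $2,\dots,a$. Its third derivatives in the direction $\eta$ vanish for weight reasons. By conjugation, it is killed by $E_a^3$ and $E_a^{*3}$.

Now remove from $\sR\sL M$ the second and fourth segments of \eqref{eq:word}, with exponent $2$. By the above and Lemma \ref{lem:word}, each letter is removed with the largest possible exponent. We obtain a module $X''$ in the category $\cS_2$ of $U''$, whose composition factors are self-dual.

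The character of $X''$ is the part of $\chi(M)$ with $\mu_1=0$. So its composition factors are among the modules $M$ and $\Delta$ of $U''$ (only $\Delta$ when $n=1$). These are pure by induction. Hence $\Phi_{2,0}(M)$ lies in degree $0$. The other non-zero spaces $\Phi_{2,\mu}(M)$ are one-dimensional, so $M$ is pure.

\smallskip\noindent
\textbf{(Step 4):} We show that $c=0$. Let $\nu$ and $\nu'$ be the words of $\ba(2,\se_1)$ and $\ba(2,0)$. They differ only in the two outer segments. We pass from $\nu$ to $\nu'$ in three moves: we separate the two interlaced copies of $\bi_\gamma$, move the second copy across the middle part, and reverse it. The first and third moves have the same degree. The second one has degree $-(\gamma,2\varpi-2\gamma)=2$.

By Lemma \ref{lem:parity}, the spaces $e(\nu)M$ and $e(\nu')M$ lie in degrees of the same parity. On the other hand, if $c\ne0$, purity shows that their graded dimensions are proportional to $[2]^l\,r(q)$ and $r(q)$, for one product $r(q)$ of quantum factorials. Since $l=\operatorname{ht}(\gamma)=2N-a-2$ is odd, this is impossible.
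\end{proof}

\section{The Tannakian group}\label{sec:tann}

\subsection{A fiber functor}
Let $\Gamma$ be the group generated by the pairs $(k,\mu)$. The functor $\Phi$ takes values in $\Gamma$-graded vector spaces.

\begin{prop}\label{prop:fiber}
On pure modules, $\Phi$ has a monoidal structure which preserves the $\Gamma$-grading. There are isomorphisms $\mathbf r_{X,Y}\colon X\odot Y\to Y\odot X$ and a symmetric bimultiplicative map $c\colon\Gamma\times\Gamma\to\{\pm1\}\subset\cor^\times$ such that
$$\Phi(\mathbf r_{X,Y})(u\otimes v)=c(\kappa,\kappa')\,v\otimes u$$
for $u\in\Phi(X)$ and $v\in\Phi(Y)$ of weights $\kappa,\kappa'\in\Gamma$.
\end{prop}
\begin{proof}
Let $X_1,\dots,X_d$ be pure modules, each lying in a single $\cS_{k_i}$. Fix $\ba=\ba(k,\mu)$ with $k=\sum k_i$, and set $\widehat X=(X_1)_{z_1}\odot\cdots\odot(X_d)_{z_d}$.

\smallskip\noindent
\textbf{(Step 1):} We describe $\Phi_\ba(\widehat X)$. By purity, it is equal to $\cor[z_1,\dots,z_d]\otimes\mathsf W$, where its degree $0$ part $\mathsf W$ is identified with $\Phi_\ba(X_1\odot\cdots\odot X_d)$.

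Let $\bd=(\ba^1,\dots,\ba^d)$ run over the decompositions of $\ba$ into vectors $\ba^i=\ba(k_i,\mu^i)$, and put $\Phi_\bd=\bigotimes_i\Phi_{\ba^i}(X_i)$. Let $\rho(\bd)$ be the shuffle which fills each block with the strands of $X_d$, then those of $X_{d-1}$, and so on. By Proposition \ref{prop:chi}\,(iv), the vectors $\tau_{\rho(\bd)}v$ with $v\in\Phi_\bd$ have the lowest degree occurring in $e_\ba\widehat X$. So they are killed by the $\tau_r$ inside the blocks. Counting dimensions, we get
\begin{equation}\label{eq:W}
\mathsf W=\bigoplus_\bd\tau_{\rho(\bd)}\Phi_\bd.
\end{equation}
Symmetric polynomials of positive degree kill $\Phi(X_i)$. Hence a polynomial which is symmetric in each block acts on $\Phi((X_i)_{z_i})$ by the substitution $x_r=z_i$.

\smallskip\noindent
\textbf{(Step 2):} We define a map $\Theta$. Invert all $z_i-z_j$. Then $x_r-x_{r'}$ is invertible for strands of different factors. For a shuffle $\sigma$, let $\Pi_\sigma=\prod(x_r-x_{r'})$, taken over the pairs $r<r'$ of equal letters crossed by $\sigma$. By \eqref{eq:phi}, $\varphi_\sigma$ is $\tau_\sigma\Pi_\sigma$ plus terms belonging to shuffles which are smaller in the Bruhat order. Hence each $u\in\widehat X$ is uniquely of the form $\sum_\sigma\varphi_\sigma u_\sigma$, with $u_\sigma$ in the outer tensor product of the factors.

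If $u\in\Phi_\ba(\widehat X)$, then $u_{\rho(\bd)}$ is killed by the $\tau_r$ inside the blocks of each $\ba^i$, by the commutation rule in \S\,\ref{ss:R}. We can therefore define
$$\Theta(u):=\bigl(\Pi_{\rho(\bd)}\,u_{\rho(\bd)}\bigr)_\bd\in\bigoplus_\bd\Phi_\bd\otimes\cor(z_1,\dots,z_d).$$
Order the $\bd$ by comparing all the partial sums $\sum_{j\le i}\sum_{s\le t}a_s^j$. The Bruhat order on the $\rho(\bd)$ is compatible with this partial order, so $\Theta$ is block unitriangular with respect to \eqref{eq:W}. Let $\Theta^{\mathrm{op}}$ be the analogous map for $X_d,\dots,X_1$. Reversing the factors replaces each partial sum by a complementary one. So $\Theta^{\mathrm{op}}$ is block unitriangular for the opposite order.

\smallskip\noindent
\textbf{(Step 3):} We show that $\Theta$ is constant. The renormalized R-matrix of two pure modules is non-zero at $z=0$. Since $\Phi$ is faithful, it has degree $0$. In particular, the exponent of $z_i-z_j$ used in the renormalization depends only on $(k_i,k_j)$, and it is bilinear. Let $\mathbf r$ be the composition of the renormalized R-matrices which reverses the $d$ factors. It has degree $0$, so it acts on $\mathsf W$ by a constant matrix.

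Before renormalization, this composition sends $\varphi_\sigma u_\sigma$ to $\varphi_\sigma\varphi_wu_\sigma^{\mathrm{op}}$, where $w$ reverses the order of the factors. We have $\varphi_\sigma\varphi_w=\varphi_{\sigma w}\Omega_\sigma$, where $\Omega_\sigma$ is the product of the polynomials $Q$ over the pairs of distinct letters crossed by $\sigma$.

For $\sigma=\rho(\bd)$, the shuffle $\sigma w$ differs from $\rho(\bd^{\mathrm{op}})$ only by the order of the factors inside the blocks. By \eqref{eq:phi}, the intertwiners inside the blocks act by $-1$ on $\Phi_\ba$. So the components of an element of $\Phi_\ba$ at these two shuffles agree up to the sign of the permutation relating them. By the last sentence of Step 1, we conclude that
\begin{equation}\label{eq:gauss}
\mathbf r=(\Theta^{\mathrm{op}})^{-1}\,C\,\Theta .
\end{equation}
Here $C$ acts on $\Phi_\bd$ as the reversal of the tensor factors, multiplied by a scalar $\pm\prod_{i<j}(z_i-z_j)^{n_{ij}}$. This scalar is a product of contributions of pairs of strands from different factors. So it is bimultiplicative in the $\ba^i$.

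Now \eqref{eq:gauss} is a Gauss decomposition of a constant matrix. By uniqueness, its three factors are constant. For $d=2$ we obtain natural isomorphisms
$$\Theta\colon\Phi(X\odot Y)\longrightarrow\Phi(X)\otimes\Phi(Y),$$
under which $\mathbf r$ becomes the flip multiplied by a bimultiplicative sign $c$.

\smallskip\noindent
\textbf{(Step 4):} We check associativity and symmetry. Let $d=3$. Define $\Theta'$ as in Step 2 for the two factors $(X_1)_{z_1}\odot(X_2)_{z_2}$ and $(X_3)_{z_3}$. This only requires inverting $z_1-z_3$ and $z_2-z_3$. The elements $\varphi_{\rho(\bd)}$ and $\Pi_{\rho(\bd)}$ factor accordingly, so
$$\Theta_{X_1,X_2,X_3}=(\Theta_{X_1,X_2}\otimes1)\,\Theta'.$$
Hence $\Theta'$ is constant. It is therefore equal to its value at $z_1=z_2$, which is $\Theta_{X_1\odot X_2,X_3}$. The other bracketing is treated in the same way, and associativity follows.

The composition of the R-matrices in the two directions is given by the product of all the polynomials $Q$. So $c(\kappa,\kappa')c(\kappa',\kappa)$ is a bimultiplicative function of $(k,k')$ alone. It is $1$ for $\kappa=\kappa'$, and the values of $k$ form a cyclic group. Hence it is identically $1$.
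\end{proof}

\subsection{Reconstruction}
Let $\cP$ be the category of subquotients of finite direct sums of $\odot$-products of generators. Its objects are pure. By Proposition \ref{prop:fiber} and \cite[Section 2]{DM82}, the functor $\Phi$ identifies $\cP$ with the category of finite-dimensional comodules over a bialgebra $\cO$. This bialgebra is generated by the matrix coefficients of the generators.

\begin{lemma}\label{lem:comm}
After rescaling the monoidal structure of $\Phi$ by signs, $\cO$ is commutative.
\end{lemma}
\begin{proof}
There is nothing to prove for $p=2$, so let $p\ne2$. Since $c$ is symmetric, we have $c(\kappa,\kappa)=(-1)^{|\kappa|}$ for a homomorphism $|\cdot|\colon\Gamma\to\Z/2$.

Let $X$ be a generator and $\kappa$ one of its weights. The $2\kappa$-weight space of $\Phi(X\odot X)$ is one-dimensional, and $\mathbf r_{X,X}$ acts on it by $(-1)^{|\kappa|}$. The two eigenspaces of the involution $\mathbf r_{X,X}$ are submodules, so they have $W$-invariant characters. Hence $|\kappa|$ is constant on the weights of $X$.

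The bicharacter $c(\kappa,\kappa')(-1)^{|\kappa||\kappa'|}$ is alternating. It can thus be written as $\sigma(\kappa,\kappa')\sigma(\kappa',\kappa)$ for a bicharacter $\sigma$ with values $\pm1$. Rescale $\Theta$ by $\sigma$. Then $\Phi(\mathbf r_{X,Y})$ is $\pm$ the flip for any two generators $X$ and $Y$. So the flip is a morphism of comodules, which means that their matrix coefficients commute.
\end{proof}

Let $\mathsf d\in\cO$ be the group-like element given by $\Delta$. The determinant of a generator is a one-dimensional comodule with character $1$, so it is a power of $\mathsf d$. Hence
$$H:=\operatorname{Spec}\cO[\mathsf d^{-1}]$$
is an affine group scheme of finite type. The weights of the generators generate $\Gamma$. So the $\Gamma$-grading defines a closed subtorus $\T\subset H$ with character group $\Gamma$.

Every finite-dimensional $H$-module becomes an object of $\cP$ after tensoring with a large power of $\mathsf d$. If the $H$-module is simple, or is a non-split extension, then so is this object. In particular:
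\begin{equation}\label{eq:H}
\parbox{0.85\textwidth}{the $\T$-characters of the simple $H$-modules are $W$-invariant and linearly independent, and each of them is given by $\chi(X)$ for a pure simple module $X$.}
\end{equation}

\begin{lemma}\label{lem:H}
The group scheme $H$ is connected. Let $H'$ be a quotient of $H$. Then the image of $\T$ is a maximal torus of $H'_{\mathrm{red}}$, and the Weyl group of the reductive quotient of $H'_{\mathrm{red}}$ contains the image of $W$.
\end{lemma}
\begin{proof}
The torus $\T$ acts trivially on the modules over the finite group $\pi_0(H)$. By \eqref{eq:H}, this group has only one simple module. If it were non-trivial, the trivial module would have a non-split self-extension. Twisting by a power of $\mathsf d$, we would contradict Lemma \ref{lem:selfext}.

If $p=0$, then $H'$ is smooth. If $p>0$, then the quotient of $H'$ by a sufficiently large Frobenius kernel is smooth, and $H'_{\mathrm{red}}$ maps to it by a bijective isogeny (\cite{Jan03}). So it suffices to treat a connected reductive quotient $\bar H$ of $H$. Its simple modules satisfy \eqref{eq:H}.

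Thus the representation ring of $\bar H$ embeds into the character ring of the image of $\T$. Comparing transcendence degrees, we see that this image is a maximal torus. Let $\bar W$ be the Weyl group, and let $w\in W$. The vertices of the weight polytope of a simple module form a single $\bar W$-orbit, and $w$ permutes them. Hence $w\la\in\bar W\la$ for every weight $\la$. A lattice is not a finite union of sublattices of smaller rank, so $w\in\bar W$.
\end{proof}

\section{Modular characters}\label{sec:main}

From now on $n\ge2$. Let $\Lambda_d$ be the set of dominant weights $\la\in\Z^n$ of $G$ with $\la_1\le d$. We denote by $V(\la)$ and $L(\la)$ the Weyl module and the simple module of $G$ over $\cor$.

\subsection{The simple modules}

\begin{prop}\label{prop:simple}
The self-dual simple modules in $\cS_{2d}$ can be labelled $D_p(d,\la)$, $\la\in\Lambda_d$, so that the following statements hold.
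\begin{enumerate}[{\rm(i)}]
\item They are pure, and $D_p(d,\la)\odot\Delta\simeq D_p(d+1,\la)$.
\item We have $\chi(D_0(d,\la))=\ch V(\la)$. For $p>0$, the character $\chi(D_p(d,\la))$ contains $y^\la$, and it is bounded above coefficientwise by $\ch V(\la)$.
\item For large $d$, the module $D_p(d,\la)$ belongs to $\cP$ and gives a simple $H$-module.
\end{enumerate}
\end{prop}
\begin{proof}
First let $p=0$, and let $\bar H$ be the reductive quotient of $H$. The generators give simple $\bar H$-modules, because their weights form single $W$-orbits. The Weyl group of $\bar H$ preserves each of these orbits. They are the vertices of a cube in Case B, of a cross-polytope in Case C, and of the two half-cubes in Case D. By Lemma \ref{lem:H}, the Weyl group is therefore $W$.

The weights of a generator lie on a sphere, so their root strings have length at most two. Hence each root $\al$ has the form $\mu-s_\al\mu$ for a weight $\mu$ of a generator. This gives exactly the root system of $G$. Thus, for each dominant $\la\in\Z^n$ and all large $d$, the category $\cP\cap\cS_{2d}$ contains a simple module with character $\ch V(\la)$.

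Let $X\in\cS_{2d}$ be self-dual and simple. Then $\chi(X)$ is a linear combination of Weyl characters, and $X\odot\Delta^{\odot j}$ is simple for all $j$. By linear independence, for large $j$ it is one of the modules just found, up to a shift. So $\chi_q(X)$ is a Weyl character times a power of $q$, and this power is trivial by self-duality. By Proposition \ref{prop:chi}\,(iii), the highest weights which occur are those in $\Lambda_d$. This proves the proposition for $p=0$.

Now let $p>0$. The reduction of $D_0(d,\la)$ is pure. It has a unique composition factor whose character contains $y^\la$, and we call it $D_p(d,\la)$. These modules are pairwise non-isomorphic and their number is $\dim K_{2d}$. So they are all the self-dual simple modules in $\cS_{2d}$, and (i) and (ii) follow.

For large $d$, the module $D_0(d,\la)$ is a composition factor of a product of generators. Then $D_p(d,\la)$ is a composition factor of the same product in characteristic $p$, so it lies in $\cP$. It gives a simple $H$-module by \eqref{eq:H}, since its character is not a sum of several characters $\chi(D_p(d',\la'))$.
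\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Assume that $p\ne2$ in Case B. For all $d\ge0$ and $\la\in\Lambda_d$, we have
$$\chi_q\bigl(D_p(d,\la)\bigr)=\ch L(\la).$$
\end{theorem}
\begin{proof}
By Proposition \ref{prop:simple}, we may assume that $p>0$. For large $d$, set
$$V:=\Phi\bigl(D_p(d,\se_1)\bigr)\otimes\mathsf d^{-d}.$$
This is a simple $H$-module with character $o(\se_1)+c$. Here $c=0$ in Cases C and D, and $c\in\{0,1\}$ in Case B. Let $H'\subset GL(V)$ be the image of $H$, and let $T'$ be the image of $\T$. The character group of $T'$ is $\Z^n$.

It suffices to prove that $(H',T')$ is isomorphic to $G$ with its maximal torus. Indeed, each $L(\la)$ is then a simple $H$-module. By \eqref{eq:H}, its character is that of some $D_p(d',\la')$. Comparing highest weights gives $\la'=\la$, and the theorem follows from Proposition \ref{prop:simple}\,(i).

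By Lemma \ref{lem:H}, $H'$ is connected, and each reflection in $W$ gives a pair of roots of the reductive quotient of $H'_{\mathrm{red}}$. Hence
\begin{equation}\label{eq:dim}
\dim H'\ge\dim G.
\end{equation}
By \eqref{eq:H}, we have $V\simeq V^*$. So $H'$ preserves a non-degenerate bilinear form, which is symmetric or skew-symmetric by Schur's lemma. If $p=2$, then $c=0$, and the form is alternating because it is $T'$-invariant. Therefore either $H'\subset Sp(V)$, or $p\ne2$ and $H'\subset SO(V)$. Recall that a closed subgroup scheme of full dimension in a smooth connected group is the whole group.

\smallskip\noindent
\textbf{(Case C):} We have $\dim SO_{2n}<\dim Sp_{2n}$. So \eqref{eq:dim} gives $H'=Sp(V)$.

\smallskip\noindent
\textbf{(Case D):} If $p\neq2$ and $H'\subset SO(V)$, then equality holds by \eqref{eq:dim}. Suppose that $H'\subset Sp(V)$. The character of the $H$-module $\Lie H'$ is $W$-invariant. So $\Lie H'$ contains either all or none of the long root spaces of $\mathfrak{sp}(V)$.

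Assume that it contains all of them. The weight spaces $(1,\dots,1,\pm1)$ of $\bigwedge^nV$ are one-dimensional, and the root vectors for $\pm2\se_n$ exchange them. So they belong to the same composition factor. By Proposition \ref{prop:simple}\,(ii), the weights of maximal length of a simple $H$-module are $W$-conjugate. These two weights are not, which is a contradiction.

Hence $\dim\Lie H'\le\dim SO_{2n}$. Together with \eqref{eq:dim} and its proof, this shows that $H'$ is smooth and reductive, with roots $\pm\se_i\pm\se_j$. Thus it has the root datum of $SO_{2n}$.

\smallskip\noindent
\textbf{(Case B):} If $c=1$, then $\dim V$ is odd, and $H'=SO(V)$ by \eqref{eq:dim}. Assume that $c=0$. As in Case C, we get $H'=Sp(V)$. Then the reductive quotient $\bar H$ of $H_{\mathrm{red}}$ maps onto $Sp(V)$, and $\T$ is a maximal torus of $\bar H$.

So $\bar H$ has a root $\al\in\Gamma$ with $p^j\al=2\se_1$ for some $j\ge0$. Its reflection fixes the weight of $\mathsf d$ and changes the sign of $\se_1$. Since $\al\in\Z^n$ and $p$ is odd, we have $\al=2\se_1$. But a weight $\kappa$ of the generator $S$ satisfies $\kappa-s_\al\kappa=\pm\se_1\notin\Z\al$. This is a contradiction.
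\end{proof}

\begin{corollary}\label{cor:dec}
Let $p>0$, with $p\ne2$ in Case B. Let $\la\in\Lambda_d$ and $\la'\in\Lambda_{d'}$. In the graded Grothendieck group, we have
\begin{align*}
[\,\overline{D_0(d,\la)}\,]&=\sum_{\mu\in\Lambda_d}[V(\la):L(\mu)]\;[D_p(d,\mu)],\\
[D_p(d,\la)\odot D_p(d',\la')]&=\sum_{\mu\in\Lambda_{d+d'}}[L(\la)\otimes L(\la'):L(\mu)]\;[D_p(d+d',\mu)],
\end{align*}
where the bar denotes reduction modulo $p$.
\end{corollary}
\begin{proof}
The modules on the left are pure, so their composition factors are among the $D_p(\,\cdot\,,\mu)$, without shifts. Apply $\chi$, and use Theorem \ref{thm:main} together with the linear independence of the characters $\ch L(\mu)$.
\end{proof}

\begin{example}
Let $G=Sp_{2n}$ and $\la=\se_1+\se_2$. The Weyl module $V(\la)$ is simple if $p\nmid n$. If $p\mid n$, it has one further composition factor, which is trivial. Hence the simple module $D_0(1,\la)$ over $R(2\varpi)$ in type $D_{3n+2}$ stays simple modulo $p$ if and only if $p\nmid n$. When $p\mid n$, its reduction has the two composition factors $D_p(1,\la)$ and $\Delta$.
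\end{example}

\end{document}
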